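\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\title[The variational Hodge conjecture in small degree]{The variational Hodge conjecture for cycles of small degree on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\let\le=\leqslant
\let\ge=\geqslant
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\Dd{\mathcal{D}}
\def\Ff{\mathcal{F}}
\def\Hh{\mathcal{H}}
\def\Oo{\mathcal{O}}
\def\Pp{\mathcal{P}}
\def\Vv{\mathcal{V}}
\def\Xx{\mathcal{X}}
\def\Zz{\mathcal{Z}}
\def\tO{\widetilde{\Omega}}
\def\tK{\widetilde{K}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\symb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

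\begin{abstract}
We prove the variational Hodge conjecture for middle-dimensional cycles of small degree on smooth complete intersections. The cycle may have any singularities and any coefficients, and the variety need not be general. Let $X$, of dimension $2k$, be cut out of a projective manifold by equations of degrees greater than $(k+2)\delta^2$. We show that a $k$-cycle on $X$ whose support has degree $\delta$ moves with $X$ whenever its class stays of Hodge type. For reduced cycles, degrees greater than $(k+2)\delta$ suffice.
\end{abstract}

\maketitle

\section{Introduction and Motivation}\label{sec.intro}

Grothendieck's variational Hodge conjecture~\cite{G} predicts that an algebraic class stays algebraic in a smooth projective family as long as it stays of Hodge type. The purpose of this paper is to prove it under a purely numerical hypothesis, which compares the degree of the cycle with the degrees of the equations of the variety. We do so by showing that ambient cohomology then detects every obstruction, of every order, to moving the cycle.

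Let $P\subseteq\PP^N$ be a complex projective manifold of dimension $2k+r$, with $k,r\ge1$. Let $X\subseteq P$ be the zero scheme of sections
\[
f_i\in H^0(P,\Oo(d_i)),\qquad i=1,\dots,r,
\]
and assume that $X$ is smooth of dimension $2k$. A \emph{family} will mean a pair of smooth projective families $\Xx\subseteq\Pp\subseteq\PP^N\times B$ with fibers $X\subseteq P$ at $0\in B$, such that, locally on $B$, $\Xx$ is cut out of $\Pp$ by sections of the $\Oo(d_i)$. The manifold $P$ is allowed to move. By the hard Lefschetz theorem, $H^{2k}(X_b)$ is the direct sum of the image of $H^{2k}(P_b)$ and its orthogonal complement, the vanishing cohomology.

Let
\[
Z=\sum\nolimits_i a_iZ_i,\qquad a_i\in\CC^*,
\]
where the $Z_i\subseteq X$ are distinct irreducible subvarieties of dimension $k$. Write $|Z|$ for the support. The \emph{levels} of $Z$ are the reduced cycles $Z^{(a)}=\sum_{a_i=a}Z_i$. Put
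\[
\delta=\sum\nolimits_i\deg Z_i,\qquad
e=\begin{cases}\delta&\text{if all the $a_i$ are equal,}\\ \delta^2&\text{otherwise.}\end{cases}
\]
Our hypothesis is
\begin{equation}\label{eq.bound}
\min\nolimits_i d_i>(k+2)\,e.
\end{equation}
It does not involve $P$, $N$, $r$, or the size of the coefficients.

\begin{thm}\label{thm.main}
Assume~\eqref{eq.bound}. For a family over a disc, let $\lambda_t\in H^{2k}(X_t,\CC)$ be the flat transport of $[Z]$. The following are equivalent:
\begin{enumerate}
\item[i)] The vanishing component of $\lambda_t$ lies in $F^kH^{2k}(X_t)$ for all $t$.
\item[ii)] $\lambda_t$ lies in $F^kH^{2k}(X_t)$ for all $t$.
\item[iii)] Over a smaller disc, each level $Z^{(a)}$ is the $k$-cycle of the central fiber of a flat family of closed subschemes of the $X_t$.
\end{enumerate}
\end{thm}

The variational Hodge conjecture for $[Z]$ follows, along every component of its Hodge locus (Corollary~\ref{cor.vhc}). When $P=\PP^N$, the middle dimension is the only one in which the conjecture has content.

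We prove nothing about cycles whose degree is large compared with the $d_i$. Some lower bound on the $d_i$, at least linear in $\delta$, is necessary for the theorem (\S\ref{sec.cor}). It is also necessary to work with cycles. The central fiber in iii) may have embedded components, and we give an example where the reduced subscheme $|Z|$ does not deform.

The method is to deform $Z$ only at its generic points, where it is smooth. Such a deformation may have poles. We ask only that the poles cancel in its class in local cohomology. This requirement has two consequences. First, a trace argument produces equations of degree $e$ for the deformation, \emph{whatever its order}. Second, these equations place the next obstruction in a group computed by a Koszul complex whose relevant twists are smaller than the $d_i$. By Akizuki--Nakano vanishing, that group injects into ambient cohomology. The same vanishing forces the resulting lift of the class to come from a normal vector field, and so the process can be repeated.

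\section{Relation to semiregularity}\label{sec.semireg}

Bloch~\cite{B} proved the variational Hodge conjecture for a local complete intersection $Z\subseteq X$ of codimension $k$ whose semiregularity map
\[
H^1(N_{Z/X})\longrightarrow H^{k+1}(\Omega_X^{k-1})
\]
is injective. Buchweitz and Flenner~\cite{BF} extended the theory to sheaves, and Pridham~\cite{Pr} treated all obstructions for perfect complexes. In each case one deforms a given object, and the difficulty is to find objects for which the map is injective.

For hypersurfaces of degree $d$ in $\PP^{2k+1}$, the conjecture has been established for several kinds of cycles. Dan and Kaur~\cite{DK} showed that a smooth $Z$ is semiregular in a hypersurface of sufficiently large degree. Complete intersections $Z\subseteq\PP^{2k+1}$ were treated by Dan~\cite{D} and Kloosterman~\cite{K1}. Combinations of two linear spaces, or of two complete intersections, have been studied by Villaflor~\cite{V} and Kloosterman~\cite{K2,K3}, following questions of Movasati. These last arguments rest on the tangent space to the Hodge locus. Already for two linear spaces that locus can be singular, and in low degree it can have extra components through special hypersurfaces~\cite{K2}.

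The closest result for general cycles is Otwinowska's~\cite{O}. Consider a vanishing class on a hypersurface of degree $d$ in a fixed manifold $P$, and suppose its Hodge locus has codimension at most $b\,d^k/k!$. She shows that the class is spanned by the vanishing components of subvarieties of small degree, provided $d\ge Cb^{\alpha}$, with $C$ depending on $P$ and $\alpha$ exponential in $h^0(\Oo_P(1))$. This gives the variational statement along those components of a Hodge locus which are known to have small codimension. Theorem~\ref{thm.main} needs no information about the codimension. It applies to every component through every $X$, and it identifies the deformed cycle.

Our point of view comes from Burchard and Clemens~\cite{BC}. They encode deformations of a submanifold by sections of local cohomology sheaves subject to a multiplicativity condition, pair the higher obstructions with ambient cohomology, and express the hope that this will lead to variational Hodge theorems. We use the same sheaves for singular cycles. In our situation the counterpart of their multiplicativity condition is forced by a vanishing theorem.

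We borrow three other ideas. The description of families of cycles by traces and by relative fundamental classes is due to Barlet~\cite{Ba} and Ang\'eniol~\cite{An}. The use of absolute differentials to differentiate a family of cycles appears in~\cite{B} and~\cite{GG}. Gaining one order by integrating a first-order deformation is the $T^1$-lifting principle of Ran~\cite{R} and Kawamata~\cite{Ka}.

The objects we deform are defined in \S\S\ref{sec.local}--\ref{sec.generic}, and their equations are constructed in \S\ref{sec.equations}. The vanishing theorem is in \S\ref{sec.vanish}, and the Hodge condition enters in \S\ref{sec.gauss}. Theorem~\ref{thm.main} is proved in \S\ref{sec.crit}, with two coordinate computations left to the Appendix. Consequences and examples are in \S\ref{sec.cor}.

\section{Review of local cohomology}\label{sec.local}

\subsection{Differential forms}
Fix a family over a disc with coordinate $t$. Put $A_n=\CC[t]/(t^{n+1})$, and let $X_n\subseteq P_n$ be the induced projective schemes over $A_n$. We use the Zariski topology.

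We write $\Omega^p_{X_n}$ for forms relative to $A_n$, and $\Omega^p_{X_n/\CC}$ for absolute forms. We also need the locally free sheaf
\[
\tO^p_{X_n}=\Omega^p_{X_{n+1}/\CC}\otimes_{A_{n+1}}A_n,
\]
which is an extension of $\Omega^p_{X_n}$ by $dt\wedge\Omega^{p-1}_{X_n}$. There are natural surjections
\[
\Omega^p_{X_{n+1}/\CC}\longrightarrow\tO^p_{X_n}\longrightarrow\Omega^p_{X_n/\CC}\longrightarrow\Omega^p_{X_n}.
\]
With the same notation on $P_n$, define
\[
K^p_n=\ker\left(\Omega^p_{P_n}\to\Omega^p_{X_n}\right),\qquad
\tK^p_n=\ker\left(\tO^p_{P_n}\to\tO^p_{X_n}\right).
\]
These sheaves are flat over $A_n$ and compatible with reduction, and the sequence
\begin{equation}\label{eq.K}
0\longrightarrow K^{p-1}_n\xrightarrow{\,dt\wedge\,}\tK^p_n\longrightarrow K^p_n\longrightarrow0
\end{equation}
is exact.

\subsection{Depth}
Let $\Ff$ be a coherent sheaf on $P_n$ and $q$ an integer. Suppose that, for every closed subset $W$ of dimension at most $k$,
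\begin{equation}\label{eq.depth}
\Hh^j_W(\Ff)=0\qquad\text{for }j<q+k-\dim W.
\end{equation}
Then the following standard facts hold when $\dim W=k$:
\begin{enumerate}
\item[a)] $H^q_W(\Ff)=H^0(\Hh^q_W(\Ff))$.
\item[b)] A section of $\Hh^q_W(\Ff)$ is determined by its germs at the generic points of the $k$-dimensional components of $W$.
\item[c)] If $V\subseteq P_n$ is a subscheme with support $W$, then $\Ext^q_{P_n}(\Oo_V,\Ff)$ is the group of sections of $\Hh^q_W(\Ff)$ annihilated by the ideal of $V$.
\end{enumerate}

Condition~\eqref{eq.depth} holds with $q=k$ for all our sheaves of forms on $X_n$, because locally they are successive extensions of free $\Oo_X$-modules. Likewise it holds with $q=k+r$ for forms on $P_n$. By the long exact sequence it holds with $q=k+1$ for $K^p_n$, $\tK^p_n$ and their twists. We also obtain an exact sequence
\begin{equation}\label{eq.beta}
0\longrightarrow\Hh^k_W(\Omega^p_{X_n})\xrightarrow{\ \beta\ }\Hh^{k+1}_W(K^p_n)\longrightarrow\Hh^{k+1}_W(\Omega^p_{P_n}),
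\end{equation}
and the same sequence with tildes. The last term vanishes if $r\ge2$.

\section{Generic deformations and their classes}\label{sec.generic}

Let $\eta_i$ be the generic point of $Z_i$.

\begin{dfn}
A generic deformation of $Z$ of order $n$ is a choice, for each $i$, of an ideal
\[
J_i=(z_1,\dots,z_k)\subseteq\Oo_{X_n,\eta_i}
\]
whose generators reduce modulo $t$ to generators of the maximal ideal of $\Oo_{X,\eta_i}$.
\end{dfn}

We denote by $Y\subseteq X_n$ the schematic closure of the union of the subschemes defined by the $J_i$. It is smooth over $A_n$ at each $\eta_i$ and has no embedded points. In general it is not flat over $A_n$.

The \emph{class} of the generic deformation is
\begin{equation}\label{eq.class}
\gamma=\sum\nolimits_i a_i\symb{dz_1\wedge\dots\wedge dz_k}{z_1,\dots,z_k}\in\bigoplus\nolimits_i H^k_{\eta_i}\left(\Omega^k_{X_n/\CC}\right).
\end{equation}
The symbol stands for the \v{C}ech class of $dz_1\wedge\dots\wedge dz_k/z_1\cdots z_k$. It is closed under $d$ and annihilated by $J_i$. By the transformation law for such symbols, it does not depend on the generators.

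\begin{dfn}
A generic deformation is regular if $\gamma$ extends to a global section of $\Hh^k_{|Z|}(\Omega^k_{X_n/\CC})$.
\end{dfn}

By b), the extension is unique, closed, and annihilated by the ideal of $Y$. We call it $\gamma$ again, and write $\bar\gamma$ for its image in $\Hh^k_{|Z|}(\Omega^k_{X_n})$. The generic deformation of order $0$ is regular, since $\gamma$ is then the usual cycle class of $Z$ with supports.

As a local example, take $Z=a\{u=0\}+b\{v=0\}$ in the $(u,v)$-plane. The equations $u=t/(av)$ and $v=t/(bu)$ define a generic deformation of order $1$, with a pole on each branch. It is regular, because its class is the polar part of the single form
\[
a\,\frac{du}{u}+b\,\frac{dv}{v}-d\left(\frac{t}{uv}\right).
\]

\section{Equations of bounded degree}\label{sec.equations}

In this section we fix a regular generic deformation of order $n$. Write $A=A_n$ and $S=A[x_0,\dots,x_N]$, and let $I\subseteq S$ be the saturated ideal of $Y$.

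After a $\CC$-linear change of coordinates, the forms $x=(x_0,\dots,x_k)$ have no common zero on $|Z|$. They define a finite map $\pi:Y\to\PP^k_A$, which is \'etale at the $\eta_i$. Put
\[
L=A\otimes_\CC\CC(x),\qquad Q=(S/I)\otimes_{A[x]}L=\prod\nolimits_iQ_i,
\]
with one factor for each $Z_i$. Then $Q$ is an \'etale $L$-algebra of rank $\delta$ containing $S/I$. The derivations $\partial_j=\partial/\partial x_j$ of $L$, for $0\le j\le k$, extend uniquely to $Q$. Define the weighted trace
\[
\tr=\sum\nolimits_ia_i\Tr_{Q_i/L}:Q\longrightarrow L.
\]

\begin{lem}\label{lem.trace}
For all $u,v\in S$, both $\tr(u)$ and $\tr(u\,\partial_jv)$ lie in $A[x]$.
\end{lem}

\textbf{Proof:} Let $\alpha$ be a relative $k$-form on $X_n\cap\{x_0\ne0\}$. On that open set, $\alpha\wedge\bar\gamma$ is a section of
\[
\omega_Y=\mathcal{E}xt^k_{X_n}\left(\Oo_Y,\Omega^{2k}_{X_n}\right).
\]
This is the lowest cohomology sheaf of the relative dualizing complex of $Y$ over $A$. Duality for the finite map $\pi$, which requires no flatness, gives a trace $\pi_*\omega_Y\to\Omega^k_{\PP^k_A}$ \cite[Chapter III]{H}. Near $\eta_i$, the section $\alpha\wedge\bar\gamma$ corresponds, up to a universal sign, to the form $a_i\alpha|_Y$. Where $\pi$ is \'etale, the trace is the usual one. So the weighted trace of $\alpha|_Y$ is regular on $\{x_0\ne0\}\subseteq\PP^k_A$.

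We may assume that $u$ and $v$ are homogeneous. Let $u'$ and $v'$ be their dehomogenizations, put $s_j=x_j/x_0$, and take for $\alpha$ the forms
\[
u'\,ds_1\wedge\dots\wedge ds_k,\qquad
u'\,dv'\wedge ds_1\wedge\dots\wedge\widehat{ds_j}\wedge\dots\wedge ds_k.
\]
We find that $\tr(u)$ and $\tr(u\,\partial_jv)$, for $j\ge1$, lie in $A[x,1/x_0]$. Euler's identity $\sum_jx_j\partial_jv=(\deg v)v$ gives the same for $j=0$. By symmetry these elements also lie in $A[x,1/x_1]$, and hence in $A[x]$.\qed\bigskip

\begin{lem}\label{lem.eq}
There are forms $g_1,\dots,g_s\in I$ of degree $e$, and polynomial vector fields $\theta_0,\dots,\theta_k$ whose coefficients are forms in $S$ of a common degree at most $e$, such that:
\begin{enumerate}
\item[i)] The common zero set of the $g_\nu$ is $|Z|$, and they generate the ideal of $Y$ in $\PP^N_A$ at each $\eta_i$.
\item[ii)] $\theta_j(I)\subseteq I$, and the $\theta_j$ span the relative tangent space of the cone over $Y$ at its generic points.
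\end{enumerate}
The $g_\nu$ are given by a rule which commutes with reduction modulo powers of $t$.
\end{lem}

\textbf{Proof:} Let $y$ be a linear form over $\CC$ which generates $Q/tQ$ over $\CC(x)$. Then $1,y,\dots,y^{\delta-1}$ is a basis of $Q$ over $L$. Let $G\in L[\tau]$ be the characteristic polynomial of $y$. Call $\varphi\in Q$ \emph{admissible} if $\tr(u\varphi)\in A[x]$ for all $u\in S$. By Lemma~\ref{lem.trace}, the elements of $S/I$ and the $\partial_jx_l$, for $0\le l\le N$, are admissible.

Suppose first that the $a_i$ are not all equal. The Hankel determinant
\[
D=\det\left(\tr(y^{j+l})\right)_{0\le j,l<\delta}\in A[x]
\]
has degree $\delta(\delta-1)$. It equals $\prod_ia_i^{\deg Z_i}$ times the discriminant of $G$, so it is a unit of $L$. By Cramer's rule, $D\varphi\in\sum_{j<\delta}A[x]\,y^j$ for every admissible $\varphi$. Taking $\varphi=y^\delta$ shows that $DG$ has coefficients in $A[x]$. Thus $g=DG(y)$, read as a polynomial in $x$ and $y$, is an element of $I$ of degree $\delta^2$.

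Suppose next that the $a_i$ are all equal, so that $\tr$ is a nonzero multiple of $\Tr_{Q/L}$. By Newton's identities $G$ has coefficients in $A[x]$, and $g=G(y)\in I$ has degree $\delta$. In this case put $D=G'(y)$, a unit of $Q$ of degree $\delta-1$. Write $G(\tau)/(\tau-y)=\sum_jb_j\tau^j$ with $b_j\in S/I$. Lagrange's formula
\[
G'(y)\,\varphi=\sum\nolimits_j\Tr_{Q/L}(b_j\varphi)\,y^j
\]
shows again that $D\varphi\in S/I$ for every admissible $\varphi$.

In both cases the derivation $D\partial_j$ of $Q$ carries each $x_l$ into $S/I$. It is therefore induced by a polynomial vector field $\theta_j$ with coefficients of degree $\deg D$. This proves ii).

For i) we let the pair $(x,y)$ vary. First keep $x$ fixed, and complete it to a coordinate system by $N-k$ general linear forms $y$. Each of the resulting $g$ involves only $x$ and its own $y$, and $\partial g/\partial y$ is a unit of $Q$. At $\eta_i$ these equations define a scheme which is \'etale over $\PP^k_A$ and contains $Y$. So it coincides with $Y$ there.

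Now let $p\in\PP^N$ be a point outside $|Z|$. A general $(N-k)$-plane through $p$ meets $|Z|$ transversally in $\delta$ points. Choose $x_1,\dots,x_k$ defining this plane. Choose $x_0$ nonzero at these $\delta$ points and at $p$, and choose $y$ so that $y/x_0$ separates all $\delta+1$ points. Modulo $t$, the polynomial $G$ then has $\delta$ distinct roots over $x(p)$, none equal to $y(p)$. So $y$ generates $Q/tQ$, and $g(p)\ne0$ modulo $t$.

By Noetherian induction, finitely many pairs $(x,y)$ suffice for i). The list of pairs depends only on $Z$, and each $g$ is given by a universal formula in the traces $\tr(y^j)$. This proves the last assertion.\qed\bigskip

\section{A vanishing theorem}\label{sec.vanish}

We use the Akizuki--Nakano theorem in the following form: for a projective manifold $M\subseteq\PP^N$, we have $H^q(\Omega^p_M(m))=0$ if $m<0$ and $p+q<\dim M$.

\begin{lem}\label{lem.nakano}
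If $p+q\le2k$ and $m<\min_id_i$, then $H^q(P_n,K^p_n(m))=0$.
\end{lem}

\textbf{Proof:} Since $K^p_n$ is a successive extension of copies of $K^p_0$, we may take $n=0$. If $r=1$, apply the Akizuki--Nakano theorem to the outer terms of
\[
0\longrightarrow\Omega^p_P(m-d_1)\longrightarrow K^p_0(m)\longrightarrow\Omega^{p-1}_X(m-d_1)\longrightarrow0.
\]

If $r>1$, let $d_1$ be the largest degree, and let $P'\subseteq P$ be defined by a general section $cf_1+\sum_{i>1}h_if_i$ of $\Oo(d_1)$. It is smooth away from $X$ by Bertini's theorem. It is smooth along $X$ because the $df_i$ are independent there. Now $K^p_0$ is an extension of the corresponding sheaves for $X\subseteq P'$ and for $P'\subseteq P$. The first is covered by induction on $r$. The second is covered by the argument for $r=1$, since $\dim P'\ge2k$.\qed\bigskip

\begin{lem}\label{lem.ext}
Assume~\eqref{eq.bound}. Let $V\subseteq P_n$ have dimension $k$ and be defined by $k+r$ forms of degree $e$. Then:
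\begin{enumerate}
\item[i)] $\Ext^{k+1}(\Oo_V,K^p_n(m))=0$ for $p\le k-1$ and $m\le e$.
\item[ii)] The natural maps
\[
\Ext^{k+2}(\Oo_V,K^{k-1}_n)\to H^{k+2}(K^{k-1}_n),\qquad
\Ext^{k+1}(\Oo_V,K^{k}_n)\to H^{k+1}(K^{k}_n)
\]
are injective.
\end{enumerate}
\end{lem}

\textbf{Proof:} As $P_n$ is Cohen--Macaulay, the Koszul complex of the given forms resolves $\Oo_V$. It gives a spectral sequence
\[
E_1^{i,q}=H^q\left(K^p_n(m+ie)\right)^{\oplus\binom{k+r}{i}}\ \Longrightarrow\ \Ext^{i+q}(\Oo_V,K^p_n(m)).
\]
The natural maps in ii) are its edge maps to the column $i=0$.

In i), the terms with $i+q=k+1$ have $p+q\le2k$ and $m+ie\le(k+2)e$. In ii), the terms of the relevant total degree with $i\ge1$ have $p+q=2k+1-i\le2k$ and $ie\le(k+2)e$. All these terms vanish by Lemma~\ref{lem.nakano}.\qed\bigskip

\section{The Gauss--Manin connection}\label{sec.gauss}

To a regular generic deformation of order $n$ we attach, by~\eqref{eq.beta}, the class
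\[
\mu=\beta(\bar\gamma)\in H^{k+1}_{|Z|}(K^k_n).
\]
The next lemma is the only place where the Hodge condition is used.

\begin{lem}\label{lem.gm}
If condition i) of Theorem~\ref{thm.main} holds, the image of $\mu$ in $H^{k+1}(K^k_n)$ lifts to $H^{k+1}(\tK^k_n)$.
\end{lem}

\textbf{Proof:} The section $\gamma$ is closed, and $\Hh^j_{|Z|}(\Omega^p_{X_n/\CC})=0$ for $j<k$. So $\gamma$ defines a class in $\mathbf{H}^{2k}_{|Z|}(\Omega^{\ge k}_{X_n/\CC})$, and hence one in absolute de Rham cohomology. In the classical topology the absolute de Rham complex of $X_n$ resolves $\CC$, and the relative one resolves $A_n$. The image of our class in relative de Rham cohomology is therefore horizontal; compare~\cite{B}. With the usual normalization of the cycle class, it equals $[Z]$ at $t=0$. So it equals $\lambda$ modulo $t^{n+1}$. By construction it lies in $F^k$, and its image in $F^k/F^{k+1}=H^k(\Omega^k_{X_n})$ is the class of $\bar\gamma$.

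The splitting into ambient and vanishing cohomology is a splitting of variations of Hodge structure. Let $\lambda'$ be the vanishing component of $\lambda$. By hypothesis it is a section of $F^k$ over the whole disc, and we write $\bar\lambda'$ for its image in $F^k/F^{k+1}$. The class of $\bar\gamma$ differs from the reduction of $\bar\lambda'$ by the restriction of an element of $H^k(\Omega^k_{P_n})$. The boundary map $H^k(\Omega^k_{X_n})\to H^{k+1}(K^k_n)$ kills such restrictions. So the image of $\mu$ is the boundary of $\bar\lambda'$.

By Katz and Oda~\cite{KO}, the map $F^k/F^{k+1}\to F^{k-1}/F^k$ induced by the Gauss--Manin connection is the connecting map of
\[
0\longrightarrow dt\wedge\Omega^{k-1}_{\Xx/B}\longrightarrow\Omega^k_\Xx\longrightarrow\Omega^k_{\Xx/B}\longrightarrow0.
\]
Since $\lambda'$ is horizontal, $\bar\lambda'$ lifts to the cohomology of $\Omega^k_\Xx$. Reduce such a lift modulo $t^{n+1}$ and take its boundary in $H^{k+1}(\tK^k_n)$.\qed\bigskip

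\section{The deformation criterion}\label{sec.crit}

\begin{thm}\label{thm.step}
Assume~\eqref{eq.bound} and condition i) of Theorem~\ref{thm.main}. Then every regular generic deformation of $Z$ of order $n$ extends to a regular generic deformation of order $n+1$.
\end{thm}

\textbf{Proof:} Take $g_\nu$ and $\theta_j$ as in Lemma~\ref{lem.eq}. The $g_\nu$ have a base locus of dimension $k$. So $k+r$ general $\CC$-linear combinations of them define a subscheme $V\subseteq P_n$ of dimension $k$, which contains $Y$.

\emph{Step 1: lifting the class.} The ideal of $Y$ annihilates $\mu$. By c) of \S\ref{sec.local} we may regard $\mu$ as an element of $\Ext^{k+1}(\Oo_V,K^k_n)$. The sequence~\eqref{eq.K} gives a commutative square of connecting maps
\[
\begin{array}{ccc}
\Ext^{k+1}(\Oo_V,K^k_n)&\longrightarrow&\Ext^{k+2}(\Oo_V,K^{k-1}_n)\\
\downarrow&&\downarrow\\
H^{k+1}(K^k_n)&\longrightarrow&H^{k+2}(K^{k-1}_n).
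\end{array}
\]
By Lemma~\ref{lem.gm}, $\mu$ goes to zero in the lower right corner. The right vertical map is injective by Lemma~\ref{lem.ext}(ii). So $\mu$ has a lift
\[
\tilde\mu\in\Ext^{k+1}(\Oo_V,\tK^k_n),
\]
and this lift is unique by Lemma~\ref{lem.ext}(i).

\emph{Step 2: the ideal of $Y$ annihilates $\tilde\mu$.} The product $g_\nu\tilde\mu$ lies in $\Ext^{k+1}(\Oo_V,\tK^k_n(e))$ and lifts $g_\nu\mu=0$. It therefore comes from $\Ext^{k+1}(\Oo_V,K^{k-1}_n(e))$, which is zero. By Lemma~\ref{lem.eq}(i), $\tilde\mu$ is supported on $|Z|$, and the ideal of $Y$ annihilates its germs at the $\eta_i$. By b), that ideal annihilates $\tilde\mu$.

\emph{Step 3: contraction along $Y$ annihilates $\tilde\mu$.} Identify $\Oo_{P_n}(1)^{N+1}$ with the sheaf of scaling-invariant relative vector fields along the cone over $P_n$. Let $\Dd$ be the subsheaf of those fields which are tangent to the cone and annihilate $f_1,\dots,f_r$. Near $X$, it is obtained by twice taking the kernel of a surjection of vector bundles. So it is a subbundle there, and its formation commutes with restriction to $Y$.

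A local section of $\Dd$ induces a vector field on $P_n$ tangent to $X_n$. Contraction with it maps $\tK^k_n$ to $\tK^{k-1}_n$, and this operation is $\Oo$-bilinear. By Step 2, the contraction of $\tilde\mu$ with a section of $\Dd$ depends only on the restriction of that section to $Y$.

Let $\theta$ be one of the $\theta_j$, or the Euler field $\sum_lx_l\,\partial/\partial x_l$. It preserves the ideal sheaf of the cone over $Y$, which contains the local equations of the cone over $X_n$. So it defines a global section of $\Dd(m)|_Y$, with $m\le e$. We obtain a well-defined element
\[
\iota_\theta\tilde\mu\in\Ext^{k+1}(\Oo_V,\tK^{k-1}_n(m)).
\]
This group is zero by~\eqref{eq.K} and Lemma~\ref{lem.ext}(i).

\emph{Step 4: the normal vector field.} Lift the generators $z_j$ of each $J_i$ to $X_{n+1}$. By Steps 2 and 3 and Lemma~\ref{lem.A1}, we have $\tilde\mu=\beta(\tilde\gamma)$ for a global section $\tilde\gamma$ of $\Hh^k_{|Z|}(\tO^k_{X_n})$, whose germ at $\eta_i$ is
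\begin{equation}\label{eq.xi}
a_i\symb{(dz_1-\xi_1dt)\wedge\dots\wedge(dz_k-\xi_kdt)}{z_1,\dots,z_k}
\end{equation}
for unique $\xi_j\in\Oo_{Y,\eta_i}$.

We claim that $t^n$ divides each $\xi_j$. For $n=0$ there is nothing to prove. For $n\ge1$, the reduction of $\gamma$ modulo $t^n$ is a section of $\Hh^k_{|Z|}(\tO^k_{X_{n-1}})$ annihilated by the ideal of $V$. Its image under $\beta$, and the reduction of $\tilde\mu$, are two lifts of $\mu$ modulo $t^n$ of the kind considered in Step 1. By uniqueness over $A_{n-1}$ they are equal. Comparing~\eqref{eq.class} with~\eqref{eq.xi} proves the claim.

\emph{Step 5: integration.} Choose $\zeta_j\in\Oo_{X_{n+1},\eta_i}$ such that $t^n\zeta_j$ restricts to $\xi_j$, and put
\[
z_j'=z_j-\frac{t^{n+1}}{n+1}\,\zeta_j.
\]
These equations define a generic deformation of order $n+1$ extending the given one. Modulo $t^{n+1}$ we have $z_j'\equiv z_j$ and $dz_j'\equiv dz_j-t^n\zeta_j\,dt$. So the class of the new deformation reduces modulo $t^{n+1}$ to the germs of the global section $\tilde\gamma$. By Lemma~\ref{lem.A2}, the new deformation is regular.\qed\bigskip

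\textbf{Proof of Theorem~\ref{thm.main}:} The implications iii)$\Rightarrow$ii)$\Rightarrow$i) are clear, so assume i). Theorem~\ref{thm.step} gives compatible regular generic deformations of all orders. Their equations $g_\nu$ all have degree $e$ and are compatible under reduction. They therefore converge to forms over $R=\CC[[t]]$. Let $\Vv\subseteq\Xx_R$ be the subscheme these forms define.

The closed fiber of $\Vv$ has support $|Z|$. For every $n$, the ring $\Oo_{\Vv,\eta_i}/(t^{n+1})$ is flat over $A_n$, and for $n=0$ it is a field. So $\Oo_{\Vv,\eta_i}$ is a discrete valuation ring with uniformizer $t$. Hence each $\eta_i$ lies on exactly one irreducible component of $\Vv$. Let $\Zz_1,\Zz_2,\dots$ be the components so obtained, with their reduced structure. They are flat over $R$. The cycle of the closed fiber of $\Zz_l$ is the sum of those $Z_i$ which it contains, each with multiplicity one.

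We next show that $a_i$ is constant among the $Z_i$ contained in a given $\Zz_l$. Fix a projection $x$ as in \S\ref{sec.equations}. Let $E$ be the fraction field of $R[x]$, with $t$-adic completion $\widehat E=\CC(x)((t))$. Let $E_l$ be the function field of the cone over $\Zz_l$. It is finite over $E$, and
\[
E_l\otimes_E\widehat E=\prod\nolimits_{Z_i\subseteq\Zz_l}\widehat E_i,
\]
where $\widehat E_i$ is the completion of $E_l$ along $Z_i$. By Lemma~\ref{lem.trace}, applied for every $n$, the functional $\sum_ia_i\Tr_{\widehat E_i/\widehat E}$ carries each form in $R[x_0,\dots,x_N]$ to a form of the same degree in $R[x]$. So it carries $\prod_lE_l$ into $E$.

The ordinary trace form is nondegenerate, so this functional is $\varphi\mapsto\Tr(w\varphi)$ for some $w=(w_l)\in\prod_lE_l$. Extending scalars to $\widehat E$, we see that $w_l$ has image $a_i$ in $\widehat E_i$. Since the field $E_l$ embeds in $\widehat E_i$, we conclude that $w_l=a_i$ whenever $Z_i\subseteq\Zz_l$.

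The union of the $\Zz_l$ with $w_l=a$ is thus flat over $R$, and the cycle of its closed fiber is $Z^{(a)}$. It defines a formal section of the relative Hilbert scheme over the disc. By Artin's theorem~\cite{A}, a formal solution of a system of analytic equations can be approximated to any order by a convergent solution. So there is a holomorphic section over a smaller disc with the same value at $0$. This is iii).\qed\bigskip

\section{Some consequences and examples}\label{sec.cor}

\begin{cor}[Variational Hodge conjecture]\label{cor.vhc}
Consider a family over a connected complex space $B$. Let $\lambda_b\in H^{2k}(X_b,\QQ)$ be a flat section which is everywhere of type $(k,k)$. Suppose that $\lambda_0=[Z]$ and that~\eqref{eq.bound} holds. Then, on every irreducible component of $B$ through $0$, each $\lambda_b$ is the class of a rational cycle whose support has degree at most $\delta$. If $\min_id_i>(k+2)\delta^2$, this holds for all $b\in B$.
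\end{cor}

\textbf{Proof:} Let $B'$ be the set of $b$ such that $\lambda_b$ lies in the span of the classes of some effective cycles of total degree at most $\delta$. Since $\lambda_b$ is rational, it does not matter whether the span is taken over $\QQ$ or over $\CC$. The relative Chow spaces of bounded degree are proper over $B$, and the cycle class is locally constant on them. So $B'$ is a closed analytic subset of $B$.

By Theorem~\ref{thm.main}, $B'$ contains the germ of every holomorphic arc through $0$. Hence it contains a neighborhood of $0$, and so every irreducible component through $0$. Under the stronger inequality the same argument applies at each point of $B'$. Then $B'$ is open, and so equal to $B$.\qed\bigskip

Suppose that $P=\PP^N$ and $k\ge2$. Then every small deformation of $X$ is a complete intersection of the same multidegree~\cite{S}. Moreover the locus where a flat class is algebraic is a countable union of closed subvarieties of the base. So, under~\eqref{eq.bound}, the variational Hodge conjecture holds for a rational class $[Z]$ in \emph{every} smooth projective family over an irreducible variety which has $X$ as a fiber.

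\begin{cor}\label{cor.levels}
Under~\eqref{eq.bound}, in any family, the reduced germ at $0$ of the Hodge locus of $[Z]$ is the intersection of those of the levels $[Z^{(a)}]$. In particular, if $\min_id_i>(k+2)\delta^2$ and the $Z_i$ are fixed, this germ depends only on which of the coefficients $a_i$ are equal.
\end{cor}

\textbf{Proof:} By Theorem~\ref{thm.main}, the two germs contain the same arcs.\qed\bigskip

For example, let $\Pi_1$ and $\Pi_2$ be $k$-planes in any smooth hypersurface of degree $d>4(k+2)$ in $\PP^{2k+1}$, and let $a\ne0,1$. The Hodge locus of $[\Pi_1]+a[\Pi_2]$ is then supported on the locus where both planes persist. This includes planes meeting in codimension one, the case of~\cite{K3}. In this range, any excess tangent directions come from nilpotents.

\begin{cor}\label{cor.nonzero}
Under~\eqref{eq.bound}, the vanishing component of the class of a nonzero cycle $Z$ is nonzero.
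\end{cor}

\textbf{Proof:} Take $n=0$ and $V$ as in the proof of Theorem~\ref{thm.step}. The element $\mu\in\Ext^{k+1}(\Oo_V,K^k_0)$ is nonzero because $\beta$ is injective. By Lemma~\ref{lem.ext}(ii), its image in $H^{k+1}(K^k_0)$ is nonzero. So $[Z]$ does not come from $H^k(\Omega^k_P)$.\qed\bigskip

We finish with the two examples announced in \S\ref{sec.intro}.

\emph{A degree bound is necessary.} Let $X\subseteq\PP^{2k+1}$ have degree $d\ge4$ and contain a $k$-plane. Let $C$ and $C'$ be the residual cycles in two general $(k+1)$-planes through it. Then $Z=C-C'$ has class zero, and $\delta\le2d-2$. Its levels have positive degree less than $d$. They cannot deform to a very general hypersurface, on which every $k$-cycle has degree divisible by $d$.

\emph{The subscheme need not deform.} Let $Z\subseteq\PP^4\subseteq\PP^5$ be the cone over three skew lines in $\PP^3$, and let $d>144$. A general hypersurface $X\subseteq\PP^5$ of degree $d$ containing $Z$ is smooth, and any two of the three planes meet transversally in $X$. The Hilbert polynomial of $Z$ is $3\binom{m+2}{2}-4$.

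Let $M$ be the dimension of the space of forms of degree $d$, and put $c=\binom{d+2}{2}$. The space of forms together with three planes on which they vanish has dimension at least $M+27-3c$ at every point. Concurrent planes in a smooth hypersurface lie in its tangent hyperplane, so concurrent triples near $Z$ depend on $5+4+12=21$ parameters. They contribute a locus of dimension only $M+25-3c$. There is therefore a deformation of $X$ over a disc in which the three planes persist but cease to be concurrent.

For $t\ne0$ the planes meet pairwise in three distinct points, and their union has Hilbert polynomial $3\binom{m+2}{2}-3$. By Corollary~\ref{cor.nonzero}, applied to a difference of two cycles of degree $3$, any flat deformation of the subscheme $Z$ in this family would contain that union. This is impossible, because its Hilbert polynomial is too small. So the cycle $Z$ moves with $X$, while the subscheme $Z$ does not.

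\appendix

\section{Local coordinates}\label{sec.coords}

We keep the notation of the proof of Theorem~\ref{thm.step}.

\begin{lem}\label{lem.A1}
Let $\tilde\mu$ be a global section of $\Hh^{k+1}_{|Z|}(\tK^k_n)$ lifting $\beta(\bar\gamma)$. Suppose that it is annihilated by the ideal of $Y$, and by contraction with the $\theta_j$ and with the Euler field. Then $\tilde\mu=\beta(\tilde\gamma)$ for a global section $\tilde\gamma$ of $\Hh^k_{|Z|}(\tO^k_{X_n})$ with germs of the form~\eqref{eq.xi}.
\end{lem}

\textbf{Proof:} By~\eqref{eq.beta}, $\tilde\gamma$ exists once the image of $\tilde\mu$ in $\Hh^{k+1}_{|Z|}(\tO^k_{P_n})$ vanishes. This is automatic if $r\ge2$. If $r=1$, it can be checked at each $\eta_i$, as follows.

We may assume that $x_0\ne0$ at $\eta_i$. Put $f=f_1/x_0^{d_1}$, choose relative \'etale coordinates $f,w_1,\dots,w_{2k}$ on $P_{n+1}$, and put $w_0=t$. Then $\tK^p_n$ is free, with basis the forms $f\,dw_\sigma$ for $|\sigma|=p$ and $df\wedge dw_\rho$ for $|\rho|=p-1$. Write
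\[
\tilde\mu=\sum\nolimits_\sigma h_\sigma\otimes f\,dw_\sigma+\sum\nolimits_\rho h'_\rho\otimes df\wedge dw_\rho,
\qquad h_\sigma,h'_\rho\in H^{k+1}_{\eta_i}(\Oo_{P_n}).
\]
In the coordinates $(x_0,f,w)$ on the cone, the field
\[
x_0\frac{\partial}{\partial x_0}-d_1f\frac{\partial}{\partial f}
\]
is a section of $\Dd$ which agrees with the Euler field along $Y$. Its contraction with $\tilde\mu$ is $-d_1\sum_\rho h'_\rho\otimes f\,dw_\rho$. The $f\,dw_\rho$ are part of a basis of $\tK^{k-1}_n$, so every $h'_\rho$ vanishes. Also $f\tilde\mu=0$, so $fh_\sigma=0$. The image $\sum_\sigma fh_\sigma\otimes dw_\sigma$ of $\tilde\mu$ is therefore zero, as required.

The map $\beta$ is injective and $\Oo$-linear, and it commutes with contraction by sections of $\Dd$. So $J_i$ annihilates $\tilde\gamma$, and its germ at $\eta_i$ is
\[
\symb{\omega}{z_1,\dots,z_k}
\]
for a unique $\omega\in\tO^k_{X_n}\otimes\Oo_{Y,\eta_i}$. Complete the $z_j$ to relative \'etale coordinates $u_1,\dots,u_k,z_1,\dots,z_k$. By Lemma~\ref{lem.eq}(ii), contraction with each $\partial/\partial u_j$ annihilates $\omega$. So $\omega$ is a $k$-form in $dt,dz_1,\dots,dz_k$ alone. The coefficient of $dz_1\wedge\dots\wedge dz_k$ is $a_i$, since $\tilde\gamma$ lifts $\bar\gamma$. Every such form can be written uniquely as $a_i\bigwedge_j(dz_j-\xi_jdt)$.\qed\bigskip

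\begin{lem}\label{lem.A2}
A generic deformation of order $n+1$ is regular if the reduction of its class modulo $t^{n+1}$ extends to a global section of $\Hh^k_{|Z|}(\tO^k_{X_n})$.
\end{lem}

\textbf{Proof:} Extensions are unique, so the question is local. Over an affine open set $U\subseteq X$, the scheme $X_{n+1}$ is isomorphic to $U\times\Spec A_{n+1}$. The class can then be written
\[
\sum_{j=0}^{n+1}t^jc_j+\sum_{j=0}^{n}t^j\,dt\wedge b_j,
\]
where $c_j\in\bigoplus_iH^k_{\eta_i}(\Omega^k_U)$ and $b_j\in\bigoplus_iH^k_{\eta_i}(\Omega^{k-1}_U)$. By hypothesis, every coefficient except possibly $c_{n+1}$ extends over $U$. The class is closed, and the coefficient of $t^n\,dt$ in its differential gives
\[
(n+1)\,c_{n+1}=db_n.
\]
So $c_{n+1}$ extends as well.\qed

\begin{thebibliography}{GG}

\bibitem[An]{An} B. Ang\'eniol, \emph{Familles de cycles alg\'ebriques -- sch\'ema de Chow}, Lecture Notes in Math. 896, Springer, 1981.

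\bibitem[A]{A} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[Ba]{Ba} D. Barlet, \emph{Espace analytique r\'eduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie}, Lecture Notes in Math. 482, Springer, 1975, 1--158.

\bibitem[B]{B} S. Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent. Math. \textbf{17} (1972), 51--66.

\bibitem[BF]{BF} R.-O. Buchweitz and H. Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math. \textbf{137} (2003), 135--210.

\bibitem[BC]{BC} P. Burchard and H. Clemens, \emph{Normal differential operators and deformation theory}, arXiv preprint, November 1998.

\bibitem[D]{D} A. Dan, \emph{Noether--Lefschetz locus and a special case of the variational Hodge conjecture}, arXiv:1404.7519.

\bibitem[DK]{DK} A. Dan and I. Kaur, \emph{Semi-regular varieties and variational Hodge conjecture}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 297--300.

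\bibitem[GG]{GG} M. Green and P. Griffiths, \emph{On the tangent space to the space of algebraic cycles on a smooth algebraic variety}, Annals of Math. Studies 157, Princeton, 2005.

\bibitem[G]{G} A. Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{29} (1966), 95--103.

\bibitem[H]{H} R. Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, Springer, 1966.

\bibitem[KO]{KO} N. Katz and T. Oda, \emph{On the differentiation of de Rham cohomology classes with respect to parameters}, J. Math. Kyoto Univ. \textbf{8} (1968), 199--213.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Unobstructed deformations -- a remark on a paper of Z. Ran}, J. Algebraic Geom. \textbf{1} (1992), 183--190.

\bibitem[K1]{K1} R. Kloosterman, \emph{Variational Hodge conjecture for complete intersections on hypersurfaces in projective space}, arXiv:2104.14845.

\bibitem[K2]{K2} R. Kloosterman, \emph{On a conjecture on Hodge loci of linear combinations of linear subvarieties}, arXiv:2312.12363.

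\bibitem[K3]{K3} R. Kloosterman, \emph{Hodge loci associated with linear subspaces intersecting in codimension one}, arXiv:2401.10775.

\bibitem[O]{O} A. Otwinowska, \emph{Sur les vari\'et\'es de Hodge des hypersurfaces}, arXiv:math/0401092.

\bibitem[P]{Pr} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, arXiv:1208.3111.

\bibitem[R]{R} Z. Ran, \emph{Hodge theory and the Hilbert scheme}, J. Differential Geom. \textbf{37} (1993), 191--198.

\bibitem[S]{S} E. Sernesi, \emph{Small deformations of global complete intersections}, Boll. Un. Mat. Ital. (4) \textbf{12} (1975), 138--146.

\bibitem[V]{V} R. Villaflor Loyola, \emph{Periods of complete intersection algebraic cycles}, arXiv:1812.03964.

\end{thebibliography}

\end{document}
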